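# Weighted Multicut in Single-Exponential Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** In Weighted Edge Multicut we are given an edge-weighted undirected graph, a set of terminal pairs, and integers $k$ and $\mathbf w$. We ask whether at most $k$ edges of total weight at most $\mathbf w$ separate every pair. Galby, Marx, Schepper, Sharma and Tale solved this problem on trees in time $2^{O(k^4)}n^{O(1)}$. Kim et al. later reached general graphs, in time $2^{k^{O(1)}}n^{O(1)}$.

We give a randomized algorithm for general graphs that runs in time $2^{O(k)}(n+\mathbf w)^{O(1)}$. The dependence on $k$ is optimal under the randomized Exponential Time Hypothesis. For weights of arbitrary magnitude we obtain a $(1+\varepsilon)$-approximation in time $2^{O(k)}(n/\varepsilon)^{O(1)}$. On trees we get the same bounds for vertex deletion, and a single-exponential algorithm parameterized by the number of leaves. The proofs use neither flow augmentation nor important separators.

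## 1 Introduction

Let $G$ be an undirected graph and $\mathcal P$ a set of terminal pairs. A *multicut* is a set of edges, or of vertices, that meets every path joining a terminal pair. Marx and Razgon [14] and Bousquet, Daligault and Thomassé [2] showed that finding a multicut of size $k$ is fixed-parameter tractable. To our knowledge, the best published running time is $k^{O(k)}n^{O(1)}$, due to Chu et al. [4]. Lokshtanov et al. [13] gave a 2-approximation in time $2^{O(k)}n^{O(1)}$.

**Weighted Multicut.** These algorithms exchange parts of a solution for other cuts of the same size, which is unsafe when there are weights. Even the case of trees was left open by Bousquet et al. [3]. Galby et al. [6] settled it in time $2^{O(k^4)}n^{O(1)}$, using the flow augmentation of Kim, Kratsch, Pilipczuk and Wahlström [11]. Kim, Masařík, Pilipczuk, Sharma and Wahlström [12] then handled all graphs in time $2^{k^{O(1)}}n^{O(1)}$, with an exponent of large degree.

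**Main Result.** We determine the correct dependence on $k$ for the following problem, when the weights are polynomially bounded.

> **Weighted Edge Multicut**
> **Input:** An undirected graph $G$, terminal pairs $\mathcal P$, weights $\mathrm{wt}:E(G)\to\mathbb N$, and integers $k,\mathbf w$.
> **Question:** Is there a multicut $Z\subseteq E(G)$ with $|Z|\le k$ and $\mathrm{wt}(Z)\le\mathbf w$?

**Theorem 1.1.** *Weighted Edge Multicut can be solved in randomized time $2^{O(k)}(n+\mathbf w)^{O(1)}$.*

Vertex Cover is the special case of unit weights on a star [8]. Hence time $2^{o(k)}n^{O(1)}$ would contradict the randomized Exponential Time Hypothesis [9].

Our running time is polynomial in $\mathbf w$, whereas those of [6, 12] are polynomial in $\log\mathbf w$. We do not obtain an exact single-exponential algorithm for exponentially large weights. For such weights we get the following.

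**Corollary 1.2.** *For weights given in binary, one can find a multicut of at most $k$ edges whose weight is within a factor $1+\varepsilon$ of the lightest such multicut, in randomized time $2^{O(k)}(n/\varepsilon)^{O(1)}$.*

**Trees and Structural Parameterizations.** Galby et al. study the vertex deletion version on trees, which they call wMC-Tree. They ask for faster algorithms. They also ask about the number of leaves as a parameter when both budgets are present. We answer both questions for polynomially bounded weights.

**Theorem 1.3.** *wMC-Tree can be solved in randomized time $2^{O(k)}(n+\mathbf w)^{O(1)}$.*

**Theorem 1.4.** *wMC-Tree can be solved in deterministic time $2^{O(\ell)}(n+\mathbf w)^{O(1)}$ on trees with $\ell$ leaves.*

**Our Methods.** The *width* of a 2-CNF formula is the size of a largest antichain in its implication order. We construct a formula of width $O(k)$ which, with probability $2^{-O(k)}$, has a model describing a given solution. We then optimize over its models by counting them.

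Placing the solution in a lattice of small width is the idea behind flow augmentation [11]. There, the cut edges are located in many successive rounds. We locate them all at once. Suppose the cut edges lie in a known rooted tree. At each branching node we guess how many of them lie on the lighter side, which costs $O(k)$ bits in total. We show that the cuts agreeing with such guesses in two trees form a lattice. Suitable trees come from a random ear decomposition, built by a dual version of Karger's contraction process [10].

To count models we apply summation by parts, which halves the width. The resulting identity resembles the inclusion–exclusion formulas given by Scarf complexes [1]. We group its terms by degree vectors, in the spirit of [15, 5], and compute the groups by a form of deferred acceptance [7].

**Organization.** Section 2 fixes notation. Section 3 treats formulas of bounded width, and Section 4 builds lattices from trees. Section 5 proves Theorem 1.1 and Corollary 1.2. Section 6 proves Theorems 1.3 and 1.4.

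## 2 Notation and Preliminaries

We write $[m]=\{1,\dots,m\}$, and $n$ for the input size. Weights above $\mathbf w$ are replaced by $\mathbf w+1$. Our randomized algorithms never accept a No-instance. On a Yes-instance they find a solution with probability at least $1/2$.

**Graphs and Trees.** Parallel edges are allowed. An undirected edge gives two arcs, and $\bar e$ is the reverse of the arc $e$. The set of arcs leaving $X$ is $\delta(X)$.

In a rooted tree, $u$ is *under* $v$ if $u=v$ or $u$ is a descendant of $v$. An *ideal* is a node set $A$ that contains the root and is closed under taking parents. Its *boundary* $\partial A$ consists of the nodes outside $A$ whose parent is in $A$. Every antichain avoiding the root is the boundary of exactly one ideal. A tree is *binary* if each node has at most two children.

**Formulas.** A *formula* is a 2-CNF formula. We identify a model with its set of true variables. Write $u\preceq v$ if every model containing $v$ contains $u$. The *width* is the largest number of pairwise incomparable variables.

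We use three standard facts. Adding clauses does not increase the width. The models are closed under taking the majority of three. By Dilworth's theorem, the variables of a formula of width $k$ can be split in polynomial time into $k$ chains, such that every model meets each chain in a prefix.

**Lattices.** Let $\mathcal L$ be a family of subsets of $U$. A *forcing step* is a polynomial-time procedure that takes a set $Y\notin\mathcal L$. It either finds an element outside $Y$ that belongs to all members containing $Y$, or reports that no member contains $Y$. Iterating it computes the least member containing $Y$. A family with a forcing step is closed under intersection, as we see by applying the step to the intersection of two members.

**Lemma 2.1.** *Suppose $\mathcal L$ has a forcing step and is closed under union. Then a formula whose models are the members of $\mathcal L$ can be computed in polynomial time.*

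*Suppose further that $k\ge1$, and every member $M$ has a set $S(M)$ of at most $k$ elements that meets $M'\setminus M$ for all members $M'\supsetneq M$. Then the formula has width at most $k$.*

*Proof.* We may assume $\mathcal L\ne\emptyset$. Let $M_u$ be the least member containing $u$. Following Birkhoff, take the clauses $u\to v$ for $v\in M_u$, the clause $\neg u$ if $M_u$ does not exist, and unit clauses for the elements of the least member.

Let $u_1,\dots,u_p$ be pairwise incomparable, with $p\ge2$. Then none of them is constant. Let $M$ be the union of the members containing no $u_j$. If $v\in M_{u_j}\setminus M$, then $M_v$ contains some $u_i$. Since $M_v\subseteq M_{u_j}$, we get $i=j$ and $M_v=M_{u_j}$. So the sets $M_{u_j}\setminus M$ are pairwise disjoint. Each meets $S(M)$, because $M\cup M_{u_j}$ is a member. ∎

## 3 Optimizing over Formulas of Bounded Width

In this section we prove the following tool.

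**Theorem 3.1.** *Given a formula of width $k$ and positive rational weights $\varphi(u)$ on its variables, the sum $\sum_M\prod_{u\in M}\varphi(u)$ over all models $M$ can be computed in time $2^{O(k)}n^{O(1)}$.*

Let $y$ range over a product $D_0\times\dots\times D_m$ of finite linear orders, with $|D_0|=1$. A *condition owned by $d$* says that $y_d$ lies in a given upward closed subset of $D_d$. A *selector* is a list of conditions, the last of which always holds. It *selects* the first condition that holds.

Given $k$ selectors, let $u_i(y)$ be the position chosen by selector $i$. Let $c_d(y)$ be the number of selected conditions owned by $d$. We encode an element of a linear order by Boolean variables saying which thresholds it reaches.

**Lemma 3.2.** *For every $c\in\mathbb N^{m+1}$ with sum $k$, a formula for $\mathcal L_c=\{(y,-u(y)):c(y)=c\}$ can be computed in polynomial time.*

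*Proof.* We give a forcing step for a pair $(y,-u)$. If a condition before position $u_i$ holds, decrease $u_i$.

Otherwise, suppose fewer than $c_d$ selectors $i$ have at position $u_i$ a true condition owned by $d$. Then increase $y_d$, or report failure if this is impossible. To justify this, consider a member $(y^*,-u^*)\ge(y,-u)$ with $y^*_d=y_d$. Its $c_d$ selected conditions owned by $d$ hold at $y$. They sit at positions $u_i^*\le u_i$, hence at $u_i$, which is a contradiction.

If neither rule applies, the pair is a member, since $\sum_dc_d=k$.

Now let $z$ be the coordinatewise maximum of $y$ and $y'$, where $c(y)=c(y')=c$. Then $u(z)=\min(u(y),u(y'))$. If $y_d\ge y'_d$, every condition owned by $d$ and selected at $z$ is also selected at $y$. Hence $c(z)\le c$, and equality holds because the sums agree. So Lemma 2.1 applies. ∎

**Lemma 3.3.** *Let $\Psi$ have $N$ variables and width $k\ge2$. Let its weights be nonzero elements of $\mathbb F_p$, where $p>6kN$. In time $2^{O(k)}(N+p)^{O(1)}$, its weighted sum can be written as a linear combination of the weighted sums of $2^{O(k)}$ formulas. These have width at most $k/2$, at most $6kN$ variables, and nonzero weights.*

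*Proof.* Split the variables into $k$ chains. A model becomes an integer vector $x\in\prod_i\{0,\dots,N_i\}$, of weight $\prod_i\varphi_i(x_i)$. Remove the clauses that involve only one chain, and set $\varphi_i$ to zero on the values they exclude.

For a *direction* $d=(i,\pm)$ put $y_d=\pm x_i$. Every literal has the form $y_d<a$. Whenever two clauses share a literal and their other literals have the same direction, delete the weaker clause. At most $4kN$ occurrences of literals remain. Add the unit clauses $x_i>-\frac12$ and $x_i<N_i+\frac12$.

Choose non-integer thresholds so that all occurrences in a coordinate switch at different values of $x_i$. Call these values the *gates* of the coordinate. There are at most $6kN$ gates, and each belongs to one clause.

*Summation by parts.* For a gate $\theta$ of coordinate $i$, let
$$\Phi_i(\theta)=\gamma_i+\sum_{0\le a<\theta}\varphi_i(a),$$
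where $a$ ranges over integers and $\gamma_i$ is chosen to make all these values nonzero. The total weight between two consecutive gates is the difference of their $\Phi_i$-values. So the weighted sum equals
$$\sum_g\Delta(g)\prod_i\Phi_i(g_i),\qquad\text{where}\quad \Delta(g)=\sum_{\epsilon\in\{\pm1\}^k}\mathbf 1(g+\eta\epsilon)\prod_i(-\epsilon_i).$$
Here $g$ ranges over vectors of gates, $\eta>0$ is tiny, and $\mathbf 1$ indicates that all clauses hold.

At $g$, call the literal $y_d<a$ *true*, *tight* or *false* according as $y_d<a$, $y_d=a$ or $y_d>a$. Each coordinate $i$ has exactly one tight literal. Let its direction be $(i,s_i)$.

The sum $\Delta(g)$ factors over the clauses. A clause with neither a true nor a tight literal contributes $0$. So does a clause with both. A clause with a true literal and no tight one contributes $1$. Any other clause contributes $-\prod(-s_i)$, with the product over its tight literals.

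Call $g$ *critical* if no factor vanishes. Let $P$ be the set of coordinates whose tight literal shares its clause with another tight literal. For critical $g$ we get $\Delta(g)=(-1)^{|P|/2}\prod_is_i$.

*Classes of critical vectors.* Fix $s$ and $P$. Selector $i$ lists the clauses with a literal $y_{(i,s_i)}<a$, by increasing $a$. The last of them is a unit clause. Its condition always holds and is owned by $0$.

Any other listed clause has a second literal, on a coordinate $j\ne i$. Its condition says that this literal is false, or, if $i,j\in P$, that it is false or tight. The condition is owned by the direction of that literal.

We claim that $g$ is critical with data $(s,P)$ if and only if:

1. selector $i$ selects the clause of the gate $g_i$, and that gate has sign $s_i$, for each $i$;
2. no clause has only false literals;
3. for $i\in P$, each clause of selector $i$ whose literal on $i$ is not true has a second literal, which is not false.

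Suppose $g$ is critical with these data. Items 2 and 3 are immediate, and the clause of $g_i$ satisfies its condition. An earlier clause has a false literal on $i$. So its second literal is true, or is tight on a coordinate outside $P$. In both cases its condition fails.

Conversely, items 1 and 3 show that the other literal in the clause of $g_i$ is tight if $i\in P$, and is false or absent if $i\notin P$. With item 2, this proves the claim.

Split the critical vectors further by the owner counts $c\in\mathbb N^{2k+1}$, which sum to $k$. This gives $2^{O(k)}$ classes, and $\Delta$ is constant on each.

Each class $K$ is described by a formula on the thresholds of $g$. To get it, take the formula of Lemma 3.2, substitute $y_{(j,\pm)}=\pm g_j$, and tie $u_i$ to $g_i$ as in item 1. Items 2 and 3 are themselves 2-clauses.

No two members of $K$ differ in just one coordinate $i$. Indeed, selector $i$ reads only the other coordinates, and it determines $g_i$.

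*The width.* Discard empty classes. Fix $g^0\in K$, and split $K$ into $2^k$ parts by specifying for each $i$ whether $g_i\ge g_i^0$ or $g_i<g^0_i$. In each part, orient the threshold variables away from $g^0$.

The members of a part are closed under intersection, which is the majority with $g^0$. The union of two members contained in a third member is their majority, so it is also a member.

Let $u$ be a nonconstant variable of the part, and let $M$ be the least member containing $u$. Let $M^-$ be the union of the members properly contained in $M$. This is a member that avoids $u$. Every variable of $M\setminus M^-$ is equivalent to $u$. Since $M$ and $M^-$ differ in two coordinates, $u$ is equivalent to variables in two different coordinates.

Variables in the same coordinate are comparable. So incomparable variables use disjoint pairs of coordinates, and the width is at most $k/2$.

Finally, give each threshold variable the ratio of the two adjacent values of $\Phi_i$ as its weight. The weight of a model is then a fixed multiple of $\prod_i\Phi_i(g_i)$. ∎

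*Proof of Theorem 3.1.* For width at most one, the models are among the prefixes of a single chain and can be listed. Otherwise we apply Lemma 3.3 recursively. There are $2^{O(k+k/2+\cdots)}=2^{O(k)}$ calls. Each has at most $N^*=N(6k)^{\log_2k}\le2^{O(k)}N$ variables.

We run this modulo $O(n)$ small primes above $N^*$ that divide no numerator or denominator of a weight. After clearing denominators, the answer is an integer with $O(n)$ bits. Chinese remaindering recovers it. ∎

**Corollary 3.4.** *Take a formula of width $k$, and a constant number of affine functions of its variables with integer coefficients of absolute value at most $U$. In time $2^{O(k)}(n+U)^{O(1)}$ we can find all attainable vectors of function values, and a model for each.*

*Proof.* Encode the functions injectively as one affine function with polynomially bounded coefficients $a_u$. Use the weights $\beta^{a_u}$, where $\beta=2^{N+1}$ and $N$ is the number of variables. The digits of the sum in base $\beta$ count the models of each value. To find a model, add unit clauses one at a time. ∎

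## 4 Lattices of Tree Ideals

### 4.1 Tokens

Let $F$ be a binary rooted tree. A *configuration* is a pair $C=(A,L)$, where $A$ is an ideal and $L\subseteq A$ is a set of leaves of $F$. Its *tokens* are the nodes of $\partial A\cup L$. Let $\tau(v)$ be the number of tokens under $v$. Call $v$ *loaded* if a node of $\partial A$ is under it.

Write $(A,L)\le(A',L')$ if $A\subseteq A'$ and $L'\cap A\subseteq L$. The following is immediate.

> (O) If $C\le C'$ and $u\in A$ is unloaded in $C$, then $u$ is unloaded in $C'$ and $\tau'(u)\le\tau(u)$.

A *labeling* assigns to each node $v$ with two children an integer $\sigma(v)\ge1$. It also calls one child *light* and the other *heavy*.

Call $v$ *constrained* if it is loaded and has two children, both with tokens under them. A constrained node *fits* if its light child has exactly $\sigma(v)$ tokens under it and its heavy child is loaded. All other nodes fit by convention. A configuration is *$m$-regular* if it has exactly $m$ tokens and all nodes fit. Throughout, $m\ge1$.

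**Lemma 4.1.** *Choose each light child uniformly, and each $\sigma(v)\in[m]$ with probability proportional to $\sigma(v)^{-2}$, all independently. A given configuration with $m$ tokens is then $m$-regular with probability at least $64^{-m}$.*

*Proof.* There are fewer than $m$ constrained nodes. At each we prescribe a light child, together with its token count as $\sigma(v)$.

If one child is unloaded, we prescribe that child. These subtrees are disjoint, so their counts have product at most $2^m$.

Otherwise we prescribe the child with fewer tokens. In a tree with $m$ leaves and two children at each inner node, the product of the smaller leaf counts is at most $2^{m-1}/m$. This follows by induction, since for $a\le b$ and $a+b=m$ we have
$$a\cdot\frac{2^{a-1}}a\cdot\frac{2^{b-1}}b\le\frac{2^{m-1}}m.$$

Thus $\prod\sigma(v)\le4^m$. Each prescribed label has probability at least $1/(4\sigma(v)^2)$. ∎

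**Lemma 4.2.** *Let $C=(A,L)$ be a configuration that is not $m$-regular. The following can be done in polynomial time.*

*(a) If $C$ has at most $m$ tokens, find a node of $\partial A$ that lies in $A^*$ for every $m$-regular $C^*\ge C$, or report that no such $C^*$ exists.*

*(b) If $C$ has at least $m$ tokens, find a node of $A$ that lies outside $A^*$ for every $m$-regular $C^*\le C$.*

*Proof.* At a node $v$ with two children, we write $a$ for the light child, $b$ for the heavy child, and $\sigma=\sigma(v)$.

(a) If the root is unloaded, then $C$ has fewer than $m$ tokens, and by (O) there is no $C^*$. Otherwise we give each loaded node a demand $\rho(v)$ with this property:

> if $v$ is loaded in $C^*$, then $\tau^*(v)\ge\rho(v)$.

The root has demand $m$, and an only child inherits the demand of its parent. For loaded children of a node with two children, set
$$\rho(a)=\begin{cases}\min\{\sigma,\rho(v)\}&\text{if $b$ is loaded},\\ \rho(v)&\text{otherwise},\end{cases}$$
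$$\rho(b)=\begin{cases}\rho(v)&\text{if $a$ is unloaded and }\tau(a)<\sigma,\\ \rho(v)-\sigma&\text{otherwise}.\end{cases}$$

We check the property. Suppose $a$ is loaded in $C^*$. Either $\tau^*(b)=0$, or $\tau^*(a)=\sigma$ and $b$ is loaded in $C^*$, hence in $C$. This justifies $\rho(a)$. Suppose $b$ is loaded in $C^*$. Then $\tau^*(a)\in\{0,\sigma\}$. By (O), it is $0$ if $a$ is unloaded and $\tau(a)<\sigma$. This justifies $\rho(b)$.

If some $z\in\partial A$ has $\rho(z)\ge2$, then $z\notin\partial A^*$. So $z\in A^*$, and we output $z$.

Suppose there is no such $z$. We show bottom-up that every loaded $v$ has $\tau(v)\ge\rho(v)$, with equality only if all nodes under $v$ fit. Boundary nodes and nodes with one child are immediate. The remaining cases are these.

- Both children are loaded and $\sigma\le\rho(v)$. Then $\tau(a)\ge\sigma$ and $\tau(b)\ge\rho(v)-\sigma$. Equality requires equality in both.
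- Both children are loaded and $\sigma>\rho(v)$. Then $\tau(v)>\tau(a)\ge\rho(v)$.
- Only $a$ is loaded. Then $\tau(v)\ge\rho(v)+\tau(b)$, and equality requires $\tau(b)=0$.
- Only $b$ is loaded. If $\tau(a)\ge\sigma$, then $\tau(v)\ge\rho(v)+\tau(a)-\sigma$. Otherwise $\tau(v)\ge\rho(v)+\tau(a)$. Equality requires $\tau(a)\in\{0,\sigma\}$.

At the root this shows that $C$ is $m$-regular, a contradiction.

(b) We give a bound $\rho(v)\ge1$ to some nodes with $\tau(v)>0$, with this property:

> if $v\in A^*\cup\partial A^*$, then $v$ is loaded in $C^*$ and $\tau^*(v)\le\rho(v)$.

The root is loaded or has more than $m$ tokens, since $C$ is not $m$-regular. By (O) we can give it the bound $m$.

Let $v\in A$ have a bound. To check the property for its children we may assume $v\in A^*$.

- *The node $v$ is a leaf.* Then it cannot be both in $A^*$ and loaded in $C^*$. Output $v$.
- *Two children have tokens.* By (O), both have tokens in $C^*$. So $\tau^*(a)=\sigma$, and $b$ is loaded in $C^*$. If $\rho(v)\le\sigma$ this is impossible, and we output $v$. Otherwise set $\rho(b)=\rho(v)-\sigma$. Also set $\rho(a)=\sigma$, provided that $a$ is loaded or $\tau(a)>\sigma$. By (O), $a$ is then loaded in $C^*$.
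- *Exactly one child $u$ has tokens.* Set $\rho(u)=\rho(v)$, provided that $u$ is loaded or $\tau(u)\ge\rho(v)$. If $u$ were unloaded in $C^*$, then (O) would give $\tau^*(u)\ge\rho(v)$. The loaded node $v$ would have one further token, which is impossible.

Suppose nothing is output. We show bottom-up that every $v$ with a bound has $\tau(v)\le\rho(v)$, with equality only if $v$ is loaded and all nodes under it fit. This is clear on $\partial A$.

In the second case, $\tau(a)\le\sigma$ and $\tau(b)\le\rho(v)-\sigma$. Equality makes $b$ loaded and $v$ fit. All nodes under $a$ then fit too, by induction or because $a$ is unloaded. In the third case we use induction if $u$ has a bound, and otherwise $\tau(v)<\rho(v)$.

At the root we again find that $C$ is $m$-regular, a contradiction. ∎

We use the lemma as follows. Suppose $C_1$ has no more tokens than $C_2$, and they are not both $m$-regular. Then (a) applies to $C_1$, or (b) applies to $C_2$.

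### 4.2 Maximal Pairs

Let $T_1,T_2$ be binary rooted trees, and let some leaves of $T_1$ be matched to *partners* among the leaves of $T_2$. Consider ideals $A$ of $T_1$ and $B$ of $T_2$.

The pair $(A,B)$ is *compatible* if no leaf in $A$ has its partner in $B$. A *witness* for $z\in\partial B$ is a leaf in $A$ whose partner is under $z$. Witnesses for $z\in\partial A$ are defined symmetrically. A compatible pair is *maximal* if every boundary node has a witness.

We encode a pair by the variables "$v\in A$" and "$v\notin B$". Intersection then corresponds to $(A\cap A',B\cup B')$.

**Lemma 4.3.** *Given $k$, a randomized polynomial-time algorithm outputs a formula of width at most $k$. Its models are maximal pairs and are closed under intersection. Each maximal pair with $1\le|\partial A|+|\partial B|\le k$ is a model with probability $2^{-O(k)}$.*

*Proof.* Choose $m\in[k]$ at random, and label both trees as in Lemma 4.1. Fix an order on the leaves. For a compatible pair, let $L_1$ consist of the first witness of each node of $\partial B$ that has one. Define $L_2$ symmetrically.

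Let $\mathcal L$ be the family of maximal pairs for which $(A,L_1)$ and $(B,L_2)$ are both $m$-regular. In a maximal pair, both configurations have $|\partial A|+|\partial B|$ tokens. So Lemma 4.1 gives the probability bound.

Let $(A,B)$ and $(A^*,B^*)$ be compatible, with $A\subseteq A^*$ and $B\supseteq B^*$. We claim that $(A,L_1)\le(A^*,L_1^*)$.

Let $t\in A$ be the first witness of $z^*\in\partial B^*$. Its partner is outside $B$, so it is under some $z\in\partial B$. This $z$ is under $z^*$. Every witness of $z$ in $A$ is a witness of $z^*$ in $A^*$. Hence $t$ is the first witness of $z$, which proves the claim. Symmetrically, $(B^*,L_2^*)\le(B,L_2)$.

The forcing step takes a pair of ideals and uses the first applicable rule.

1. If a leaf in $A$ has its partner in $B$, remove the partner from $B$.
2. If $z\in\partial A$ has no witness, add it to $A$. This is valid because $z$ has no witness in any smaller $B^*$ either.
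3. Now $|\partial A|+|L_1|\le|\partial A|+|\partial B|=|\partial B|+|L_2|$. If the two configurations are not both $m$-regular, use Lemma 4.2 to enlarge $A$ or shrink $B$.

Here and below, removing a node removes its subtree, and removing the root means failure. If no rule applies, then equality holds in rule 3, so the pair is in $\mathcal L$.

Thus $\mathcal L$ is closed under intersection. Exchanging the two trees shows that it is closed under union.

All members have exactly $m$ boundary nodes. So a strictly larger member must add a node of $\partial A$ to $A$, or remove the parent of a node of $\partial B$ from $B$. Lemma 2.1 completes the proof. ∎

### 4.3 Aligned Cuts

Let $\Psi$ be a formula with a variable $\top$ that is forced to be true. A *routed digraph* over $\Psi$ consists of the following.

- A digraph $H$. Each vertex is either a literal of $\Psi$ or a *new* vertex. Every new vertex is joined to $\top$ by a path all of whose arcs have their reverse in $H$.
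- Two rooted forests $F_1,F_2$. Each root carries a literal of $\Psi$, called its *trigger*.
- For each arc $e$ of $H$, a node $e^1$ of $F_1$ and a node $e^2$ of $F_2$. Different arcs have different nodes. The remaining nodes are *auxiliary*.

A *state* consists of a model of $\Psi$, a set $X\subseteq V(H)$, and node sets $A$ of $F_1$ and $B$ of $F_2$. A literal vertex lies in $X$ exactly when it is true.

A node is *open* if its parent is in $A$ or $B$, or if it is a root with a true trigger. We require all nodes of $A$ and $B$ to be open. We write $\partial A$ and $\partial B$ for the other open nodes.

The state is *aligned* if two conditions hold.

- **(A1)** For each arc $e=(u,v)$: if $e^1$ is open then $u\in X$, and if $e^1\in A$ then $v\in X$. If $e^2$ is open then $v\notin X$, and if $e^2\in B$ then $u\notin X$.
- **(A2)** $\partial A=\{e^1:e\in\delta(X)\}$ and $\partial B=\{e^2:e\in\delta(X)\}$.

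**Lemma 4.4.** *Given a routed digraph over a formula of width at most $k$, a randomized polynomial-time algorithm outputs a formula of width $O(k)$ whose models describe aligned states. Each aligned state with $|\delta(X)|\le k$ is described by a model with probability $2^{-O(k)}$.*

*Proof.* We first eliminate the triggers. Add two vertices $s$ and $t$. For each of the at most $k$ chains $u_1,\dots,u_p$ of $\Psi$, add the paths
$$s\to u_1\to\dots\to u_p\to t\qquad\text{and}\qquad s\to\neg u_p\to\dots\to\neg u_1\to t.$$

Add a global root to each forest. The arcs of each new path form a path below this root, in their own order in $F_1$ and in reverse order in $F_2$. In $F_1$, attach an old root with trigger $\lambda$ to the node of the path arc entering $\lambda$. In $F_2$, attach it to the node of the path arc leaving $\neg\lambda$. Make both trees binary by inserting auxiliary nodes.

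Now forget $\Psi$. Consider triples $(A,X,B)$ in which $A,B$ are ideals, $s\in X$ and $t\notin X$. If such a triple satisfies (A1) and (A2), then each new path has exactly one arc in $\delta(X)$. So $X$ meets it in a prefix. If, moreover, the literals in $X$ form a model of $\Psi$, then an old root is open exactly when its trigger is true. Hence aligned states correspond to such triples, with at most $2k$ additional arcs in $\delta(X)$.

Choose $m\in[3k]$ at random and label both trees as in Lemma 4.1. Let $\mathcal L$ be the family of triples that satisfy (A1) and (A2), and for which $(A,\emptyset)$ and $(B,\emptyset)$ are $m$-regular. We order triples so that $A$ and $X$ grow while $B$ shrinks.

The forcing step uses the first applicable rule, and fails if $t$ enters $X$.

1. If (A1) is violated, repair it by enlarging $X$ in the case of $e^1$, or by shrinking $B$ in the case of $e^2$.
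2. If $e=(u,v)\in\delta(X)$ and $e^2\notin\partial B$, add $v$ to $X$. Indeed, $e^2\notin B$ by (A1), so its parent is outside $B$. Thus $e$ is not cut in any larger member.
3. If a node of $\partial A$ is not of the form $e^1$ with $e\in\delta(X)$, add it to $A$. Indeed, it is auxiliary, or by (A1) both ends of its arc are in $X$. So it is not a boundary node of any larger member.
4. Now $|\partial A|\le|\delta(X)|\le|\partial B|$. If the two configurations are not both $m$-regular, apply Lemma 4.2.

If no rule applies, all three sizes equal $m$ and the triple is in $\mathcal L$. So $\mathcal L$ is closed under intersection. Reversing the arcs, complementing $X$ and exchanging the trees gives closure under union.

A member is determined by $\delta(X)$. For literals this follows from the prefix property, and for new vertices from their paths to $\top$. Since $|\partial A|=m$ in all members, every strictly larger member adds a node of $\partial A$ to $A$. Lemma 2.1 gives a formula of width at most $3k$.

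Finally, add clauses saying that the literals in $X$ form a model of $\Psi$. The probability bound follows from Lemma 4.1. ∎

**Corollary 4.5.** *Let $\Psi$ have width at most $k$, and let $\lambda_j\wedge\mu_j$ be a list of conjunctions of literals. A randomized polynomial-time algorithm outputs a formula $\Psi'$ of width $O(k)$ with these properties:*

- *every model of $\Psi'$ extends a model of $\Psi$;*
- *on models of $\Psi'$, the truth value of each conjunction is a given affine function of the variables, with coefficients in $\{-1,0,1\}$;*
- *each model of $\Psi$ that satisfies at most $k$ of the conjunctions extends with probability $2^{-O(k)}$.*

*Proof.* Let $H$ have the arcs $e_j=(\lambda_j,\neg\mu_j)$. Make $e_j^1$ and $e^2_j$ isolated roots, with triggers $\lambda_j$ and $\mu_j$.

Every model of $\Psi$ gives an aligned state: put each open node into $A$ or $B$ unless its arc is in $\delta(X)$. An arc is in $\delta(X)$ exactly when its conjunction holds. In any aligned state, the truth value of the conjunction is $[\lambda_j]-[e^1_j\in A]$. Apply Lemma 4.4. ∎

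## 5 Weighted Edge Multicut Parameterized by the Solution Size

Let $G$ be a connected graph with a root $r$ and a set of vertex pairs called *conflicts*. A set $X$ with $r\in X\ne V(G)$ is a *core* if:

- $G[X]$ is connected and $X$ contains no conflict;
- every component of $G-X$ has a vertex in conflict with a vertex of $X$.

We call the components of $G-X$ *shadows*. The main step is the following theorem.

**Theorem 5.1.** *Given $k$, a randomized polynomial-time algorithm outputs a formula of width $O(k)$ whose variables include $V(G)$. Each core $X$ with $|\delta(X)|\le k$ is the restriction of a model with probability $2^{-O(k)}$.*

We double every edge, so that $G$ is 2-edge-connected. Fix a core $X$, and let $Z$ be the set of the at most $2k$ edges leaving it. The arcs of $\delta(X)$ are the *cut arcs*.

### 5.1 A Random Ear Decomposition

An ear decomposition builds $G$ from $r$ by adding paths one at a time. The ends of each path are already present and may coincide. Its inner vertices are new.

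Deleting $Z$ splits an ear into segments. The *form* of the ear lists the components of $G-Z$ that contain these segments, in order.

**Lemma 5.2.** *A randomized polynomial-time algorithm outputs an ear decomposition with the following property, with probability at least $7^{-|Z|}$. Every ear has the form $X$, $D$, $XD$, $DX$ or $XDX$ for a shadow $D$. Every shadow $D$ has exactly one ear of the form $XDX$.*

*Proof.* In a 2-edge-connected graph $H$, two edges are *in series* if they are equal or form a cut. We recall the standard facts about this equivalence relation. A cycle contains all of a class or none of it. For a class $C$, the components of $H-C$, called *pieces*, are 2-edge-connected, and contracting them turns $H$ into a cycle. Every other class lies inside one piece. The piece containing $r$ is the *root piece*.

Start with $H=G$. While $H$ has an edge, choose a class $C$ uniformly at random and call the following procedure.

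> **Remove$(C)$.** While some non-root piece has an edge, choose uniformly a class $C'$ lying in a non-root piece, call Remove$(C')$, and replace $C$ by the class that now contains it. Afterwards $C$ is an ear attached to the root piece. Delete this ear.

The edges outside the piece containing $C'$ form a connected subgraph that contains $r$. So the inner call leaves them untouched. Hence Remove$(C)$ preserves the root piece of $C$, and reduces $H$ to that piece. The deleted ears, in reverse order, form an ear decomposition.

Call a class *dangerous* if it avoids $Z$ and contains a bridge of $H-Z$. At one random choice, let $q$ be the number of available classes that meet $Z$. We claim that at most $6q$ available classes are dangerous.

If $q=0$, every available edge lies in a 2-edge-connected subgraph avoiding $Z$, and the claim holds.

Otherwise, let $Z_0$ contain one edge from each of these $q$ classes. If we are inside a call Remove$(C)$, add one edge of $C$. A cycle of $H-Z_0$ through an available edge uses only available classes, and so it avoids $Z$. Hence every dangerous available class contains a bridge of $H-Z_0$.

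Contract all non-bridges of $H-Z_0$. The graph obtained from $H$ is 2-edge-connected and has cycle rank at most $q+1$. After suppressing vertices of degree two, it has at most $3(q+1)\le6q$ edges. Edges on one suppressed path are in series in $H$. This proves the claim.

So a chosen class that is dangerous or meets $Z$ is of the second kind with probability at least $1/7$. No edge belongs to two chosen classes, so the second kind occurs at most $|Z|$ times. With probability at least $7^{-|Z|}$, no dangerous class is ever chosen.

In that event the following invariant holds: each component of $G-Z$ meets $H$ in a connected or empty subgraph.

Deleting an ear that meets $Z$ preserves the invariant, since no path of $H-Z$ crosses that ear. Consider an ear that avoids $Z$. The class from which it arose also avoided $Z$ and was not dangerous. So it lay on a cycle avoiding $Z$. That cycle joins the ends of the ear inside the root piece, which is still present. Again the invariant is preserved.

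Now take a segment that contains neither end of its ear. It is a whole component of $H-Z$ just before the ear is deleted. By the invariant, it does not belong to $X$, which contains $r$. It is therefore the first appearance of a shadow in the decomposition. Conversely, each shadow first appears as such a segment. Since every edge of $Z$ joins $X$ to a shadow, the lemma follows. ∎

Assume from now on that the decomposition has this property. For each shadow $D$, fix one of the two cut arcs on its ear of form $XDX$, and call it $z_D$.

### 5.2 Route Trees

A *route tree* has a root, one node for every arc of $G$, and some *marked leaves*, each placed at a vertex of $G$. The *tail* of a marked leaf is its vertex. Each ear can be traversed in two directions. We choose parents as follows.

- If an arc is not the first in its direction of its ear, its parent is the preceding arc.
- Any other arc, and any marked leaf, with tail $r$ is a child of the root.
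- For any remaining node, its tail $u$ is an inner vertex of exactly one ear. Its parent is one of the two arcs of that ear entering $u$, chosen uniformly and independently.

The arcs above a node form a walk from $r$ to its tail, which we call its *route*. If the tail is in $X$, the route is *good* when it stays in $X$. If the tail is in a shadow $D$, the route is *good* when it stays in $X$ until it uses $z_D$, and stays in $D$ afterwards.

**Lemma 5.3.** *Let $Q$ be a set of marked leaves, cut arcs, and reverses of cut arcs other than the arcs $z_D$. All routes of $Q$ are good with probability at least $2^{-|Q|-2|Z|}$.*

*Proof.* Reveal the routes backwards. For an arc in $Q$, the part of its route on its own ear is as required, by Lemma 5.2.

When a route enters an ear that avoids $Z$, either direction keeps it in the same component. When it enters an ear that meets $Z$, one direction is correct. In the middle segment of a form $XDX$, the correct direction is towards $z_D$. Elsewhere it is towards the end of the ear that lies in the current segment.

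Each choice of the latter kind is the first one on the route of a node of $Q$, or on the route of the first arc of a directed ear that meets $Z$. There are at most $2|Z|$ such directed ears. So at most $|Q|+2|Z|$ fair coins must come out correctly. ∎

If all cut arcs have good routes, they form an antichain. Then every route contains at most one cut arc, and so it leaves $X$ at most once.

### 5.3 Proof of Theorem 5.1

We work in two passes. The first finds a formula whose literals can certify a vertex in every shadow. The second uses those literals as triggers for aligning the whole cut.

**First Pass.** Build two independent route trees $T_1,T_2$. For each conflict and each ordering $(t,s)$ of it, place a marked leaf at $t$ in $T_1$ and its partner at $s$ in $T_2$. For every shadow $D$, fix partners $t_D,s_D$ with $t_D$ at a vertex of $X$ and $s_D$ at a vertex of $D$.

By Lemma 5.3, with probability $2^{-O(k)}$ all cut arcs and all leaves $t_D$ have good routes in $T_1$.

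Let $Z_1$ be the set of cut arcs $z$ that have, under them in $T_1$, a leaf whose partner is at a vertex of $X$. Fix one such partner $s_z$ for each $z\in Z_1$. These choices do not depend on $T_2$. So with probability $2^{-O(k)}$, the following nodes have good routes in $T_2$:

- all cut arcs;
- the reverses of all cut arcs other than the arcs $z_D$;
- all leaves $s_D$ and $s_z$.

Assume both events. Make the trees binary by inserting auxiliary nodes, which we ignore when speaking of routes and of parent arcs. Let $A$ be the ideal of $T_1$ with boundary $Z_1$. Then:

> (∗) Every marked leaf in $A$ has its partner at a vertex outside $X$.

Indeed, if the route of the leaf has no cut arc, the leaf is at a vertex of $X$, and $X$ contains no conflict. Otherwise the leaf is under a cut arc outside $Z_1$, and (∗) follows from the definition of $Z_1$.

Let $Z_2$ be the set of cut arcs that have, under them in $T_2$, the partner of a leaf in $A$. Let $B$ be the ideal of $T_2$ with boundary $Z_2$.

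By (∗), the partner of any leaf in $A$ is under a cut arc, and that arc is in $Z_2$. So $(A,B)$ is compatible. The nodes of $Z_2$ have witnesses by definition, and $z\in Z_1$ has the witness $s_z\in B$. Thus $(A,B)$ is maximal. Also $z_D\in Z_2$ for every shadow $D$, because $t_D\in A$ and $s_D$ is under $z_D$.

Apply Lemma 4.3 with parameter $4k$, obtaining a formula $\Psi$. With probability $2^{-O(k)}$, the pair $(A,B)$ is a model, and we assume this.

Call an arc *sure* if it belongs to $\partial B'$ for some model $(A',B')$ of $\Psi$. This can be tested in polynomial time. Every $z_D$ is sure.

> (∗∗) If $e$ is sure and $e\notin B$, then the head of $e$ is outside $X$.

To see this, take a model with $e\in\partial B'$. Then $(A\cap A',B\cup B')$ is a model, and $e$ is on the boundary of $B\cup B'$. So $e$ has a witness in $A$. By (∗), some marked leaf under $e$ is at a vertex outside $X$.

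Since $e\notin B$, the route of this leaf leaves $X$ at or before $e$. It cannot return to $X$, as it would then have to leave a second time. This proves (∗∗).

**Second Pass.** Add the variable $\top$ to $\Psi$. Let $H$ consist of all arcs of $G$, with $r$ identified with $\top$. Let $F_1$ be the forest formed by the arcs in $T_2$, with $e^1=e$ and trigger $\top$ at every root.

The forest $F_2$ has a node $[f]$ for every arc $f$. Let $g$ be the parent arc of $\bar f$ in $T_2$. Note that $g$ and $f$ have the same head.

- If $g$ does not exist, $[f]$ is a root with trigger $\neg\top$.
- If $g$ is sure, $[f]$ is a root with trigger "$g\notin B$".
- Otherwise, the parent of $[f]$ is $[\bar g]$.

In addition, declare each sure arc $f$ *direct* with probability $1/2$. A direct arc gets a second node $\langle f\rangle$, which is an isolated root with trigger "$f\notin B$". Set $f^2=\langle f\rangle$ if $f$ is direct, and $f^2=[f]$ otherwise.

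Take the model $(A,B)$ and the set $X$. In each forest, go top-down and select every open node unless its arc is a cut arc. We show that the resulting state is aligned with probability at least $2^{-|Z|}$.

In $F_1$, the conditions (A1) and (A2) hold because all cut arcs have good routes.

In $F_2$, the arc of every open node has its head outside $X$. For roots this is (∗∗). For a child of a selected node $[\bar g]$, the arc $\bar g$ has its head outside $X$ and is not a cut arc. So its tail is outside $X$ too, and this tail is the head of the child's arc. The same reasoning shows that the arc of every selected node has its tail outside $X$. Hence (A1) holds.

Let $z\ne z_D$ be a cut arc entering $D$. Read the route of $\bar z$ backwards, as $g_1,g_2,\dots$. It runs inside $D$ until it reaches $z_D$. All arcs up to that point are under $z_D$, and hence outside $B$.

Let $g_i$ be the first sure arc among them. Then $[z],[\bar g_1],\dots,[\bar g_{i-1}]$ is a path up to a root with a true trigger. None of $\bar g_1,\dots,\bar g_{i-1}$ is a cut arc. Therefore $[z]$ is open.

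So if $z$ is a cut arc and $[z]$ is not open, then $z$ is one of the arcs $z_D$. Such an arc is sure and lies outside $B$. Hence (A2) holds provided that a cut arc $z$ is direct exactly when $[z]$ is not open. Whether $[z]$ is open does not depend on these coins. So this has probability at least $2^{-|Z|}$.

Lemma 4.4 now gives the required formula. We assumed a constant number of events, each of conditional probability $2^{-O(k)}$. ∎

### 5.4 The Algorithm

*Proof of Theorem 1.1.* We may assume that no pair has the form $(s,s)$. We use iterative compression [16], adding the terminal pairs one at a time.

From a solution for the earlier pairs, take one end of each edge, and add one end of the new pair. This gives a set $W$ of at most $k+1$ vertices that meets every path joining a terminal pair. We test the empty solution directly.

Let $Z\ne\emptyset$ be an inclusion-minimal solution. Guess a set $Q\subseteq W$ that has exactly one vertex in each component of $G-Z$ meeting $W$. There are at most $2^{k+1}$ choices.

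For $q\in Q$, let $X_q$ be the component of $G-Z$ containing $q$. The edges leaving the sets $X_q$ form a multicut contained in $Z$. By minimality, they are all of $Z$.

*The core.* For each $q\in Q$, take a copy of the component of $G$ containing $q$, with vertices $(v,q)$. Identify all vertices $(q,q)$ into a root $r$. In every copy, turn each terminal pair into a conflict. Also put $r$ in conflict with every vertex $(q',q)$ with $q'\in Q\setminus\{q\}$.

Let $X$ be the union of the sets $X_q\times\{q\}$. Then $|\delta(X)|\le2k$, and $X$ is connected and contains no conflict. To see that $X$ is a core, consider a shadow $D$ in copy $q$.

If $D$ meets some $X_{q'}$, then it contains $q'$, which is in conflict with $r$.

Otherwise $D$ avoids $W$ and contains no edge of $Z$. By minimality, restoring the edges between $X_q$ and $D$ reconnects a terminal pair. This pair is not inside $X_q$. It is not inside $D$ either, since $D$ is connected and avoids $W$. So it is a conflict between $X_q$ and $D$.

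*The formula.* Apply Theorem 5.1. Add clauses saying that $r$ is true, that no conflict has both ends true, and that $(v,q)$ and $(v,q')$ are not both true when $q\ne q'$. Every model now describes disjoint sets $X'_q$, none of which contains a terminal pair.

Let $Z'$ be the set of edges leaving these sets. The sets cover $W$ exactly when the affine function $\sum_q|X'_q\cap W|$ equals $|W|$. In that case $Z'$ is a multicut. Indeed, a terminal path avoiding $Z'$ would meet $W$, and so would lie inside one set $X'_q$.

For an edge $uv$, the indicator of $uv\in Z'$ equals
$$\sum_q\Big([(u,q)\wedge\neg(v,q)]+[(v,q)\wedge\neg(u,q)]\Big)-\sum_{q\ne q'}[(u,q)\wedge(v,q')].$$
Over all edges, the set $X$ satisfies at most $3k$ of these conjunctions. Apply Corollary 4.5 to them. The width remains $O(k)$, and $|Z'|$ and $\mathrm{wt}(Z')$ become affine functions.

By Corollary 3.4, we can search for a model that covers $W$ and has $|Z'|\le k$ and $\mathrm{wt}(Z')\le\mathbf w$. This takes time $2^{O(k)}(n+\mathbf w)^{O(1)}$.

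Any model found gives a solution. For the correct $Q$, such a model exists with probability $2^{-O(k)}$. Repeating $2^{O(k)}\log n$ times in each compression step completes the proof. ∎

*Proof of Corollary 1.2.* Guess the largest edge weight $M$ in an optimal solution, and forbid heavier edges by giving them a weight above the budget. If $M=0$, use budget zero. Otherwise round the remaining weights up to multiples of $\varepsilon M/k$. This adds at most $\varepsilon M$ to the weight of any solution. After rescaling, only budgets of size $O(k^2/\varepsilon)$ need to be tried. ∎

## 6 Vertex Deletion on Trees

*Proof of Theorem 1.3.* We start as in [6, Section 3]. Compute a minimum-size vertex multicut greedily, and reject if it has more than $k$ vertices. Let $W_0$ be its closure under least common ancestors. Then $|W_0|\le2k$, and each component of $T-W_0$ has at most two neighbors in $W_0$.

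Let $Z$ be an inclusion-minimal solution. Guess $Z\cap W_0$, delete these vertices together with the pairs they separate, and reduce both budgets. If no pair remains, check the budgets and stop. Otherwise put $W=W_0\setminus Z$. Define $Q$, the sets $X_q$, the copies and the conflicts as in Section 5.4.

By minimality, $Z\setminus W_0$ is the union of the neighborhoods $N(X_q)$. A set $X_q$ adjacent to $v\notin W_0$ contains a neighbor of the component of $v$ in $T-W_0$. So $v$ is adjacent to at most two of the sets, and $|\delta(X)|\le2k$.

A shadow $D$ in copy $q$ is the subtree beginning at some $v\in Z$. If $D$ meets $W$, then it contains a vertex of $Q$, which is in conflict with $r$.

Otherwise, take a terminal path that meets $Z$ only in $v$. It passes through $W$, so it has one end in $D$ and the other in $X_q$. Hence $X$ is a core.

Apply Theorem 5.1 and add the clauses of Section 5.4. Add further clauses making different sets $X'_q$ nonadjacent. Also require that $(v,q)$ implies $(u,q)$ when $u$ is the next vertex from $v$ towards $q$, so that each $X'_q$ is connected.

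In a model that covers $W$, the set $Z'=\bigcup_qN(X'_q)$ is a multicut. As above, each of its vertices is adjacent to at most two sets $X'_q$, and to each by one edge. So, for an arbitrary order on $Q$, the indicator of $v\in Z'$ is
$$\sum_q\sum_{u\in N(v)}[(u,q)\wedge\neg(v,q)]-\sum_{q<q'}\ \sum_{\substack{u,u'\in N(v)\\u\ne u'}}[(u,q)\wedge(u',q')].$$
The set $X$ satisfies at most $3k$ of these conjunctions. We finish with Corollaries 4.5 and 3.4, as before. ∎

The rounding used for Corollary 1.2 applies to this problem as well.

*Proof of Theorem 1.4.* Root $T$, and let $T_v$ be the subtree under $v$. Put $\beta=2^{n+1}$. We compute bottom-up the numbers
$$H(v)=\sum_S\beta^{|S|+(n+1)\mathrm{wt}(S)},$$
where $S\subseteq V(T_v)$ ranges over the multicuts for the pairs inside $T_v$. At the root, the digits of this number in base $\beta$ count the multicuts of every size and weight.

Let $\psi(v)=\beta^{1+(n+1)\mathrm{wt}(v)}\prod_cH(c)$, with the product over the children $c$ of $v$. This is the contribution of the multicuts containing $v$.

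For any other multicut $S$, the component of $v$ in $T_v-S$ is an ideal $R$ that contains no terminal pair. A terminal path that leaves $R$ either meets $\partial R$, or lies under a child of a node of $\partial R$. Therefore
$$H(v)=\psi(v)+\sum_R\prod_{z\in\partial R}\psi(z),$$
and
$$\prod_{z\in\partial R}\psi(z)=\psi(v)\prod_{u\in R}\frac{\prod_{c\text{ child of }u}\psi(c)}{\psi(u)}.$$

These ideals are the models of a formula on $V(T_v)$. Its width is at most $\ell$, because a node and its ancestor are comparable. All numbers have $(n+\mathbf w)^{O(1)}$ bits. So Theorem 3.1 evaluates the sum within the claimed time. ∎

## 7 Future Directions

The dependence on $\mathbf w$ enters only through counting. The subtractions in Lemma 3.3 have no counterpart for minimization. An algorithm that finds a minimum-weight model of a formula of width $k$ in time $2^{O(k)}n^{O(1)}$, for weights given in binary, would be the natural next step.

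Vertex deletion in general graphs also remains open. Our proof uses twice that a cut edge has only two ends: in Lemma 5.2, and in bounding the total boundary of the sets $X_q$.

Finally, Lemma 4.4 holds for arbitrary digraphs, but we know how to find the two forests only for undirected graphs. It would be interesting to know whether weighted cuts in directed graphs also admit single-exponential algorithms.
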